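\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\dV}{\,\mathrm{dV}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cY}{Y}

\begin{document}

\title[The sharp volume gap for Einstein four-manifolds]{The sharp volume gap for Einstein four-manifolds and a conformal sphere theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

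\begin{abstract}
We prove that, after the round sphere, the complex projective plane has the largest volume among all closed Einstein four-manifolds with $\Ric = 3g$. Behind this is a sharp conformally invariant theorem. A four-manifold with positive Yamabe invariant whose total $Q$-curvature is at least three quarters of that of the round sphere is either diffeomorphic to $\Sph^4$ or conformally equivalent to $\CP^2$. Both results follow from a new estimate for the Betti number $b^+$ in terms of the Weyl energy, which we prove using a matrix-valued conformal factor.
\end{abstract}

\maketitle

\section{Introduction}

By Bishop's comparison theorem, a closed Einstein $n$-manifold with $\Ric = (n-1)g$ has volume at most that of the unit sphere. A compactness argument based on \cite{Anderson} shows that the volume of any other such manifold falls short by a definite amount. Gaps of this kind are basic to the regularity theory of Einstein metrics, but the argument does not give their size, nor does it say which manifold comes second.

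Let $(X^4,g)$ be an Einstein four-manifold with $\Ric = 3g$. All manifolds are connected, and closed unless stated otherwise. The Einstein--Hilbert energy of $g$ is
\begin{align*}
\mathscr{S}[g] = \Vol(g)^{-1/2} \int_X R \dV = 12 \Vol(g)^{1/2}.
\end{align*}
The Fubini--Study metric on $\CP^2$ has $\frac34$ of the volume of $\Sph^4$, and the product metric on $\Sph^2 \times \Sph^2$ has $\frac23$ of it. Gursky, Kelleher and Streets \cite{GKS} bounded $\mathscr{S}[g]$ from above in terms of the Morse index of $g$ and the Euler characteristic of $X$, which makes precise the idea that a complicated Einstein metric has small energy. Their bound gets weaker as the Euler characteristic grows. Our first theorem is a sharp bound that holds for every topological type.

\begin{thm} \label{t:einstein}
Let $(X^4,g)$ be an Einstein four-manifold with $\Ric = 3g$ that is not isometric to the round sphere. Then
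\begin{align*}
\Vol(X,g) \leq \tfrac34 \Vol(\Sph^4), \qquad \text{that is,} \qquad \mathscr{S}[g] \leq 12\sqrt{2}\,\pi,
\end{align*}
with equality if and only if $(X,g)$ is $\CP^2$ with the Fubini--Study metric.

More precisely, if $\Vol(X,g) \geq \frac23 \Vol(\Sph^4)$, then either $(X,g)$ is $\CP^2$ or $\Sph^2 \times \Sph^2$ with its standard metric, or else $\min(b^+,b^-) \geq 16$ and $\Vol(X,g) < 0.721 \Vol(\Sph^4)$.
\end{thm}

Explicit gaps were known when the topology is restricted. A non-round Einstein metric on $\Sph^4$ has at most one third of the round volume \cite{Gursky00, GL} (see also \cite{AES}), and the results of \cite{Gursky98, GL} give Theorem \ref{t:einstein} when $k = \min(b^+,b^-)$ is at most $1$. For $k \geq 2$ and signature zero they bound the volume ratio only by $(1+k)/3$, which is no better than Bishop's theorem. One cannot expect to exclude large $k$ on topological grounds, since positive Einstein metrics on infinitely many four-manifolds have recently been announced \cite{Inf1, Inf2}. We know of no earlier explicit gap valid for all $k$. It seems likely that the last alternative in Theorem \ref{t:einstein} never occurs, so that $\Sph^2 \times \Sph^2$ comes third, but we do not prove this.

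Passing to cones gives an explicit form of Anderson's gap lemma \cite{Anderson} in dimension five.

\begin{cor} \label{c:five}
A complete Ricci-flat five-manifold with asymptotic volume ratio greater than $\frac34$ is isometric to $\mathbb{R}^5$.
\end{cor}

The Einstein equation plays only a small part in the proof. For any metric $g$ on $X^4$, let $A = \frac12(\Ric - \frac16 Rg)$ be the Schouten tensor, let $\sigma_2(A)$ be the second elementary symmetric function of its eigenvalues, and set
\begin{align*}
\sV(X,[g]) := \frac{1}{4\pi^2} \int_X \sigma_2(A) \dV = \frac{1}{16\pi^2}\int_X \Big( \tfrac{1}{24} R^2 - \tfrac12 \big|\Ric - \tfrac14 Rg\big|^2 \Big) \dV.
\end{align*}
This conformal invariant is the total $Q$-curvature of $g$ divided by that of $\Sph^4$. If $\Ric = 3g$, it equals $\Vol(X,g)/\Vol(\Sph^4)$. Gursky \cite{Gursky99} proved that $\sV \leq 1$ when the Yamabe invariant $\cY(X,[g])$ is positive, with equality only for the round conformal class. We find how far $\sV$ must drop before the topology can change.

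\begin{thm} \label{t:conformal}
Let $(X^4,g)$ be a four-manifold with $\cY(X,[g]) > 0$ and $\sV(X,[g]) \geq \frac34$. Then either $X$ is diffeomorphic to $\Sph^4$, or $(X,g)$ is conformally equivalent to $\CP^2$ with the Fubini--Study metric.
\end{thm}

The sphere theorem of Chang--Gursky--Yang \cite{CGY03}, which we use, assumes $\int |W|^2 < 4\pi^2 \chi(X)$. Equivalently, it assumes $\sV > \chi(X)/4$. Related results under a pinching of the Weyl energy are in \cite{CGZ}; see also \cite{Lai}. The hypothesis of Theorem \ref{t:conformal} does not involve $\chi(X)$, and on its face it allows the Weyl energy to be arbitrarily large. A gap theorem for $\sV$ near $1$, for Bach-flat metrics and with a non-explicit constant, is due to Chang--Qing--Yang \cite{CQY}.

What rules out large topology is the following estimate. Throughout the paper we fix
\begin{align*}
\kappa := 0.833,
\end{align*}
and we measure the Weyl tensor as an endomorphism of $\Lambda^2$.

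\begin{thm} \label{t:betti}
Let $(X^4,g)$ be an oriented four-manifold with $\cY = \cY(X,[g]) > 0$, $\sV = \sV(X,[g]) > 0$ and $b^+ \geq 1$. Then
\begin{align} \label{e:betti}
\| W^+ \|_{L^2} \geq 4\pi\kappa \sqrt{b^+\, \sV} + (1-\kappa) \frac{\cY}{\sqrt{24}}.
\end{align}
In particular,
\begin{align} \label{e:betti2}
\int_X |W^+|^2 \dV \geq 16\pi^2 \big( \kappa \sqrt{b^+} + 1 - \kappa \big)^2\, \sV.
\end{align}
\end{thm}

For $b^+ = 1$, \eqref{e:betti2} is Gursky's inequality \cite{Gursky98}, which is an equality for K\"ahler--Einstein metrics. The first bound for $b^+$ of this type is in \cite{GKS}. In terms of $\rho_+ = 24\|W^+\|_{L^2}^2/\cY^2$ it reads $b^+ \leq 3e^2(2\sqrt{\rho_+}-1)^2$, and it does not need $\sV > 0$. Its leading coefficient is $12e^2 \approx 89$. For Einstein metrics \eqref{e:betti} gives $b^+ \leq \kappa^{-2}\rho_+ < 1.45\rho_+$, while our proof of Theorem \ref{t:einstein} needs a leading coefficient of at most $\frac32$.

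To get below this threshold we do not count eigenvalues. Gursky's inequality for one harmonic form comes from a refined Kato inequality \cite{Seaman} and a conformal change of metric. We treat all the harmonic forms at once, by applying the inverse of the conformal Laplacian to their pointwise Gram matrix. This produces a positive definite matrix-valued function $M$, which serves as a conformal factor. In Section \ref{s:matrix} we prove that the conformal invariance of $\int \sigma_2(A)$ persists for such factors, up to a commutator term with a favorable sign. In Section \ref{s:betti} we prove a Kato inequality adapted to $M$. Its error is the same commutator, and the first term absorbs the second. The idea of controlling many states through one matrix-valued logarithmic derivative is borrowed from work on one-dimensional Lieb--Thirring inequalities, in particular \cite{BL} and the recent \cite{OpenAI}; see also \cite{RS}. The final choice of conformal representative is that of \cite{GKS}, which goes back to \cite{Gursky00}.

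\section{General matrix estimate} \label{s:matrix}

Let $(X^4,g)$ be a Riemannian four-manifold, and let $L = -\Delta + \frac16 R$ be its conformal Laplacian, acting on matrices entry by entry. Let $M$ be a smooth function on $X$ with values in the positive definite symmetric $N \times N$ matrices. We give the trivial bundle $E = X \times \mathbb{R}^N$ the metric
\begin{align*}
\ip{\xi,\eta} := \xi^T M^{-1} \eta,
\end{align*}
and we measure endomorphisms of $E$ in the associated Hilbert--Schmidt norm. Define
\begin{align*}
\theta := (dM) M^{-1}, \qquad \Omega := \theta \wedge \theta, \qquad P := (LM) M^{-1}.
\end{align*}
Latin indices $i,j$ refer to a local orthonormal frame $\{e_i\}$ of $TX$, and repeated ones are summed. The endomorphisms $\theta_i$ and $P$ are self-adjoint, and $\Omega_{ij} = [\theta_i,\theta_j]$ is skew-adjoint. We write $|\Omega|^2 = \sum_{i<j} |\Omega_{ij}|^2$. The aim of this section is the following inequality.

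\begin{thm} \label{t:matrix}
For every such $M$,
\begin{align} \label{e:matrix}
\int_X \tr P^2 \dV \geq \tfrac83 N \int_X \sigma_2(A) \dV + \tfrac43 \int_X |\Omega|^2 \dV.
\end{align}
\end{thm}

When $N = 1$, this is the familiar lower bound for the $L^2$-norm of the scalar curvature of $M^2 g$. The general case follows from two lemmas. Let $D$ be the trivial connection on $E$, and put
\begin{align*}
\nabla := D - \tfrac12 \theta.
\end{align*}
Both are coupled to the Levi-Civita connection when they act on tensors. We also set
\begin{align*}
H_{ij} := \nabla_i \theta_j, \qquad T := \theta_i \theta_i.
\end{align*}

\begin{lemma} \label{l:structure}
The connection $\nabla$ is compatible with the metric of $E$, and its curvature is $-\frac14 \Omega$. The endomorphisms $H_{ij}$ are self-adjoint, $H_{ij} = H_{ji}$, and
\begin{align} \label{e:P}
P = \tfrac16 R - H_{ii} - T.
\end{align}
\end{lemma}

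\begin{proof}
Since $d(M^{-1}) = -M^{-1}\theta$, we have
\begin{align*}
d\ip{\xi,\eta} = \ip{D\xi,\eta} + \ip{\xi,D\eta} - \ip{\xi,\theta\eta} = \ip{\nabla \xi,\eta} + \ip{\xi,\nabla\eta}.
\end{align*}
Next, $D_i \theta_j = (D_iD_j M) M^{-1} - \theta_j\theta_i$. Thus $d\theta = \Omega$, and the curvature of $\nabla$ is $-\frac12 d\theta + \frac14 \theta\wedge\theta = -\frac14\Omega$. Finally,
\begin{align*}
H_{ij} = D_i\theta_j - \tfrac12[\theta_i,\theta_j] = (D_iD_j M)M^{-1} - \tfrac12(\theta_i\theta_j + \theta_j\theta_i).
\end{align*}
This is self-adjoint and symmetric in $i,j$, and contracting it gives \eqref{e:P}.
\end{proof}

In analogy with the transformation law of the Schouten tensor, define
\begin{align*}
S_{ij} := \tfrac12(\theta_i\theta_j + \theta_j\theta_i) - \tfrac12 \delta_{ij} T, \qquad \widehat{A}_{ij} := A_{ij}\,\mathrm{Id} - H_{ij} + S_{ij}.
\end{align*}
Since $A_{ii} = \frac16 R$ and $S_{ii} = -T$, we have $\widehat{A}_{ii} = P$.

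\begin{lemma} \label{l:sigma2}
We have
\begin{align*}
\int_X \tr\big( P^2 - \widehat{A}_{ij}\widehat{A}_{ij} \big) \dV = 2N \int_X \sigma_2(A) \dV + \int_X |\Omega|^2 \dV.
\end{align*}
\end{lemma}

\begin{proof}
For $\End(E)$-valued symmetric two-tensors, let $B(U,V) = \tr(U_{ii}V_{jj} - U_{ij}V_{ij})$. This is a symmetric bilinear form, and the integrand on the left is $B(\widehat{A},\widehat{A})$. We compute the six terms in its expansion, writing $A$ for $A\,\mathrm{Id}$.

First, $B(A,A) = 2N\sigma_2(A)$. By the contracted Bianchi identity, $\frac16 Rg - A$ is divergence-free, so
\begin{align*}
B(A,H) = \big( \tfrac16 R\,\delta_{ij} - A_{ij} \big) \nabla_i (\tr \theta_j)
\end{align*}
integrates to zero. So does
\begin{align*}
B(H,S) = -\tfrac12 \tr(H_{ii}T) - \tr(H_{ij}\theta_i\theta_j) = -\tfrac12 \nabla_i \tr(\theta_i T).
\end{align*}
Since $\Ric = 2A + \frac16 Rg$,
\begin{align*}
B(A,S) = -\tfrac{1}{12}R \tr T - A_{ij}\tr(\theta_i\theta_j) = -\tfrac12 \Ric_{ij} \tr(\theta_i\theta_j).
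\end{align*}
For the quartic term, note that $|\Omega|^2 = -\frac12\tr(\Omega_{ij}\Omega_{ij}) = \tr T^2 - \tr(\theta_i\theta_j\theta_i\theta_j)$, and hence
\begin{align*}
B(S,S) = \tr T^2 - \tfrac12 \tr\big( \theta_i\theta_j\theta_i\theta_j + T^2 \big) = \tfrac12|\Omega|^2.
\end{align*}
The last term is given by the Bochner formula of Eells--Sampson \cite{ES}. Explicitly, Lemma \ref{l:structure} yields
\begin{align*}
\nabla_i\nabla_j\theta_i = \nabla_j\nabla_i\theta_i + \Ric_{ij}\theta_i - \tfrac14[\Omega_{ij},\theta_i],
\end{align*}
and $\tr(\theta_j[\Omega_{ij},\theta_i]) = \tr(\Omega_{ij}\Omega_{ij}) = -2|\Omega|^2$. Using $H_{ij} = H_{ji}$ and integrating by parts twice,
\begin{align*}
\int_X \tr(H_{ij}H_{ij}) \dV = -\int_X \tr(\theta_j \nabla_i\nabla_j\theta_i) \dV = \int_X \Big( \tr(H_{ii}H_{jj}) - \Ric_{ij}\tr(\theta_i\theta_j) - \tfrac12|\Omega|^2 \Big) \dV.
\end{align*}
Therefore $\int_X \big( B(H,H) + 2B(A,S) \big) \dV = \frac12\int_X |\Omega|^2 \dV$. Adding the terms proves the lemma.
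\end{proof}

\begin{proof}[Proof of Theorem \ref{t:matrix}]
Each $\widehat{A}_{ij}$ is self-adjoint and $\widehat{A}_{ii} = P$, so the Cauchy--Schwarz inequality gives $\tr(\widehat{A}_{ij}\widehat{A}_{ij}) \geq \frac14\tr P^2$. The left-hand side in Lemma \ref{l:sigma2} is thus at most $\frac34\int_X \tr P^2 \dV$.
\end{proof}

\section{Estimate for the Betti numbers} \label{s:betti}

\subsection{Background} \label{ss:background}

Let $(X^4,g)$ be oriented, with $R > 0$ and $N := b^+ \geq 1$. We normalize the inner product on two-forms by $|e^1\wedge e^2| = 1$. Choose a basis $\omega_1,\dots,\omega_N$ of the self-dual harmonic two-forms, and let $G_{ab} = \ip{\omega_a,\omega_b}$ be their pointwise Gram matrix. The Weitzenb\"ock formula gives
\begin{align} \label{e:weitz}
\tfrac12 \Delta G_{ab} = \ip{D\omega_a, D\omega_b} - 2\ip{W^+\omega_a,\omega_b} + \tfrac13 R\, G_{ab}.
\end{align}
As $R > 0$, the operator $L$ is invertible, and we define
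\begin{align*}
M := L^{-1}G.
\end{align*}
For a constant vector $\xi \neq 0$ we have $L(\xi^TM\xi) = |\sum_a \xi_a\omega_a|^2$, which is nonnegative and not identically zero. By the strong maximum principle $M$ is positive definite everywhere. We use the notation of Section \ref{s:matrix} for this $M$, so that $P = GM^{-1}$.

We regard $\omega = (\omega_1,\dots,\omega_N)$ as a section of $E \otimes \Lambda^2_+$. From now on all norms use the metric $M^{-1}$ on $E$. Both $D\omega$ and $\theta\omega = e^i \otimes \theta_i\omega$ are sections of $T^*X \otimes E \otimes \Lambda^2_+$.

\begin{lemma} \label{l:identities}
We have
\begin{align}
\int_X |D\omega|^2 \dV &= \int_X \Big( \ip{D\omega,\theta\omega} + 2\ip{W^+\omega,\omega} - \tfrac13 R|\omega|^2 \Big) \dV, \label{e:id1} \\
\int_X \ip{D\omega,\theta\omega} \dV &= \int_X \Big( |\theta\omega|^2 + \tfrac12\tr P^2 - \tfrac{1}{12}R|\omega|^2 \Big) \dV. \label{e:id2}
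\end{align}
\end{lemma}

\begin{proof}
Since $\ip{D\omega,\theta\omega} = -\frac12\tr\big( D_i(M^{-1})\, D_iG \big)$, integration by parts gives
\begin{align*}
\int_X \ip{D\omega,\theta\omega} \dV = \tfrac12\int_X \tr(M^{-1}\Delta G) \dV = \tfrac12\int_X \tr\big(\Delta(M^{-1})\, G\big) \dV.
\end{align*}
The first equality and \eqref{e:weitz} give \eqref{e:id1}. For \eqref{e:id2}, we use the second equality together with
\begin{align*}
\Delta(M^{-1}) = M^{-1}\big( 2T - (\Delta M)M^{-1} \big) = M^{-1}\big( 2T + P - \tfrac16 R \big)
\end{align*}
and the relations $\tr(TP) = |\theta\omega|^2$ and $\tr P = |\omega|^2$.
\end{proof}

\subsection{Linear algebraic estimates}

Fix a point of $X$. Given an orthonormal basis $\varepsilon_1,\varepsilon_2,\varepsilon_3$ of $\Lambda^2_+$, write $\omega = \sum_\alpha v_\alpha \otimes \varepsilon_\alpha$ with $v_\alpha \in E$. The matrix $\Gamma_{\alpha\beta} = \ip{v_\alpha,v_\beta}$ defines a nonnegative endomorphism of $\Lambda^2_+$. We choose the basis so that $\Gamma$ is diagonal, with entries $\lambda_\alpha = |v_\alpha|^2$. Since $P = \sum_\alpha v_\alpha\ip{v_\alpha,\cdot\,}$, we have $\tr P^2 = \sum_\alpha\lambda_\alpha^2$. Let $\Gamma_0$ be the trace-free part of $\Gamma$, and define
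\begin{align*}
q := \sum_{\alpha\neq\beta}\lambda_\alpha\lambda_\beta = |\omega|^4 - \tr P^2, \qquad r := \sqrt{\tfrac32}\,|\Gamma_0|.
\end{align*}

\begin{lemma} \label{l:weyl}
We have $r^2 = \tr P^2 - \frac12 q$, $\ r \leq |\omega|^2$, and $\ip{W^+\omega,\omega} \leq \sqrt{2/3}\,|W^+|\,r$.
\end{lemma}

\begin{proof}
The first claim follows from $|\Gamma_0|^2 = \tr P^2 - \frac13(\tr P^2 + q)$, and it implies the second. The third holds because $W^+$ is trace-free, so that $\ip{W^+\omega,\omega} = \tr(W^+\Gamma_0)$.
\end{proof}

The next statement takes the place of the refined Kato inequality.

\begin{prop} \label{p:kato}
Let $b$ be a real number with $3(b-1)^2 \leq b^2$. Then, pointwise,
\begin{align} \label{e:kato}
|D\omega|^2 - 2b\ip{D\omega,\theta\omega} + (2b-1)|\theta\omega|^2 \geq -(b-1)^2\,|\Omega|\sqrt{q}.
\end{align}
\end{prop}

\begin{proof}
Identify vectors with covectors, and let $J_\alpha\xi = \sqrt2\,\iota_\xi\varepsilon_\alpha$. The $J_\alpha$ are orthogonal complex structures, and $J_\alpha J_\beta = \pm J_\gamma$ when $\alpha,\beta,\gamma$ are distinct. For $U = \sum_\alpha U_\alpha\otimes\varepsilon_\alpha$ with $U_\alpha \in T^*X\otimes E$, set
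\begin{align*}
c(U) := \sum_\alpha J_\alpha U_\alpha \in T^*X\otimes E.
\end{align*}
Then $|c(U)|^2 \leq 3|U|^2$. Each $\omega_a$ is co-closed, so $c(D\omega) = 0$. Consequently
\begin{align} \label{e:square}
|D\omega - b\,\theta\omega|^2 \geq \tfrac13 b^2\,|c(\theta\omega)|^2 \geq (b-1)^2\,|c(\theta\omega)|^2.
\end{align}

We now estimate
\begin{align*}
|c(\theta\omega)|^2 = \sum_{\alpha,\beta}\sum_{i,j} \ip{v_\alpha,\theta_i\theta_jv_\beta}\ip{J_\alpha e_i,J_\beta e_j}
\end{align*}
from below. The terms with $\alpha = \beta$ add up to $|\theta\omega|^2$. For $\alpha\neq\beta$, let $\gamma$ be the third index. Then $\ip{J_\alpha e_i,J_\beta e_j} = \pm\sqrt2\,(\varepsilon_\gamma)_{ij}$, which is skew in $i,j$. Writing $\Omega^+ = \sum_\gamma \Omega_\gamma\otimes\varepsilon_\gamma$ for the self-dual part of $\Omega$, we obtain
\begin{align*}
|c(\theta\omega)|^2 - |\theta\omega|^2 = \sqrt2\sum_{\alpha\neq\beta}\pm\ip{v_\alpha,\Omega_\gamma v_\beta}.
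\end{align*}
The $v_\alpha$ are mutually orthogonal, with $|v_\alpha|^2 = \lambda_\alpha$. By the Cauchy--Schwarz inequality, the right-hand side has absolute value at most $\sqrt2\,|\Omega^+|\sqrt{q}$. Moreover,
\begin{align*}
\big( |\Omega^+|^2 - |\Omega^-|^2 \big) \dV = -\tr(\Omega\wedge\Omega) = -\tr(\theta\wedge\theta\wedge\theta\wedge\theta) = 0,
\end{align*}
because cyclically permuting four one-forms changes the sign. Hence $\sqrt2\,|\Omega^+| = |\Omega|$, and
\begin{align*}
|c(\theta\omega)|^2 \geq |\theta\omega|^2 - |\Omega|\sqrt{q}.
\end{align*}
Inserting this in \eqref{e:square} and expanding the square gives \eqref{e:kato}, since $b^2 - (b-1)^2 = 2b-1$.
\end{proof}

\subsection{A conformal representative}

We use a smoothed version of the normalization in \cite{GKS}, in which the scalar curvature is proportional to $|W^+|$.

\begin{prop} \label{p:gauge}
Suppose $\cY = \cY(X,[g]) > 0$, and let $\delta > 0$. There are a smooth metric in $[g]$, a smooth function $w > 0$ and a constant $\mu > 0$ such that, in this metric,
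\begin{align*}
\tfrac16 R = \mu w, \qquad w \geq \sqrt{\tfrac23}\,|W^+|, \qquad \|w\|_{L^2} \leq \sqrt{\tfrac23}\,\|W^+\|_{L^2} + \delta, \qquad \mu\|w\|_{L^2} \geq \tfrac16\cY.
\end{align*}
\end{prop}

\begin{proof}
Working first in the metric $g$, let $w_0 = (\frac23|W^+|^2 + \epsilon^2)^{1/2}$, where $\epsilon = \delta\Vol(g)^{-1/2}$. Let $\mu$ be the first eigenvalue of the problem $Lu = \mu w_0u$, with eigenfunction $u > 0$. By the definition of the Yamabe invariant,
\begin{align*}
\tfrac16\cY\,\|u\|_{L^4}^2 \leq \int_X uLu \dV = \mu\int_X w_0u^2 \dV.
\end{align*}
Hence $\mu > 0$, and H\"older's inequality gives $\mu\|w_0\|_{L^2} \geq \frac16\cY$. Now pass to the metric $u^2g$, and put $w = u^{-2}w_0$. The new scalar curvature is $6u^{-3}Lu = 6\mu w$. The function $|W^+|$ is multiplied by $u^{-2}$ and the volume form by $u^4$, so the remaining claims follow.
\end{proof}

\subsection{The proof of Theorem \ref{t:betti}}

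Both sides of \eqref{e:betti} are conformally invariant. We may therefore work in the metric given by Proposition \ref{p:gauge}, which has $R > 0$, and define $M$ as in \S\ref{ss:background}. Set
\begin{align*}
b := 2\kappa + \tfrac12 = 2.166, \qquad m := \frac{(b-1)^2}{2\kappa} = 0.81606\ldots.
\end{align*}
The value of $\kappa$ was chosen so that
\begin{align} \label{e:numbers}
3(b-1)^2 \leq b^2 \qquad \text{and} \qquad m^2 \leq \tfrac23.
\end{align}

We integrate \eqref{e:kato} and substitute \eqref{e:id1}. This gives
\begin{align*}
(2b-1)\int_X \big( \ip{D\omega,\theta\omega} - |\theta\omega|^2 \big) \dV \leq \int_X \Big( 2\ip{W^+\omega,\omega} - \tfrac13R|\omega|^2 + (b-1)^2|\Omega|\sqrt{q} \Big) \dV.
\end{align*}
The left-hand side is given by \eqref{e:id2}. Since $2b-1 = 4\kappa$, dividing by $\kappa$ yields
\begin{align} \label{e:upper}
2\int_X \tr P^2 \dV \leq \int_X \Big( \tfrac{2}{\kappa}\big[ \ip{W^+\omega,\omega} - \tfrac{1-\kappa}{6}R|\omega|^2 \big] + 2m|\Omega|\sqrt{q} \Big) \dV.
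\end{align}
By Lemma \ref{l:weyl} and Proposition \ref{p:gauge},
\begin{align*}
\ip{W^+\omega,\omega} - \tfrac{1-\kappa}{6}R|\omega|^2 \leq \nu\,w\,r, \qquad \text{where } \nu := \max\{0,\ 1-(1-\kappa)\mu\}.
\end{align*}
By \eqref{e:numbers},
\begin{align*}
2m|\Omega|\sqrt{q} \leq \tfrac43|\Omega|^2 + \tfrac34m^2q \leq \tfrac43|\Omega|^2 + \tfrac12q.
\end{align*}
We insert these two bounds in \eqref{e:upper}, subtract $\int_X(\tr P^2 + \frac43|\Omega|^2)\dV$ from both sides, and recall that $r^2 = \tr P^2 - \frac12q$. The result is
\begin{align*}
\int_X \Big( \tr P^2 - \tfrac43|\Omega|^2 \Big) \dV \leq \int_X \Big( \tfrac{2\nu}{\kappa}\,w\,r - r^2 \Big) \dV \leq \frac{\nu^2}{\kappa^2}\,\|w\|_{L^2}^2.
\end{align*}
By Theorem \ref{t:matrix}, the left-hand side is at least $\frac{32}{3}\pi^2b^+\sV$, which is positive. Thus $\nu > 0$, and
\begin{align*}
\kappa\sqrt{\tfrac{32}{3}\pi^2b^+\sV} \leq \|w\|_{L^2} - (1-\kappa)\mu\|w\|_{L^2} \leq \sqrt{\tfrac23}\,\|W^+\|_{L^2} + \delta - \tfrac{1-\kappa}{6}\cY.
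\end{align*}
Letting $\delta \to 0$ and multiplying by $\sqrt{3/2}$ proves \eqref{e:betti}.

Finally, a Yamabe minimizer in $[g]$ (see \cite{LP}) satisfies $\int_X R^2\dV = \cY^2$. Evaluating $\sV$ in that metric gives
\begin{align} \label{e:YV}
384\pi^2\,\sV \leq \cY^2,
\end{align}
and \eqref{e:betti2} follows from \eqref{e:betti} and \eqref{e:YV}. \qed

\section{The proof of Theorem \ref{t:conformal}}

For an oriented four-manifold with Euler characteristic $\chi$ and signature $\tau$, the Chern--Gauss--Bonnet and signature formulas combine to give
\begin{align} \label{e:CGB}
\int_X |W^\pm|^2 \dV + 8\pi^2\,\sV = 2\pi^2(2\chi \pm 3\tau).
\end{align}
We shall use three known results about four-manifolds with $\cY(X,[g]) > 0$.
\begin{enumerate}
\item[(A)] If $\sV > 0$, then $[g]$ contains a metric of positive Ricci curvature \cite{CGY02}.
\item[(B)] If $\int_X|W|^2\dV < 4\pi^2\chi$, then $X$ is diffeomorphic to $\Sph^4$ or $\mathbb{RP}^4$ \cite{CGY03}.
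\item[(C)] If $X$ is oriented, $b^+ \geq 1$ and $\int_X|W^+|^2\dV = \frac43\pi^2(2\chi+3\tau)$, then $g$ is conformal to a K\"ahler--Einstein metric \cite{Gursky98}.
\end{enumerate}
Theorem \ref{t:conformal} is contained in the following more detailed statement.

\begin{prop} \label{p:list}
Suppose $\cY(X^4,[g]) > 0$ and $\sV = \sV(X,[g]) \geq \frac23$. Then $X$ is simply connected, and one of the following holds.
\begin{enumerate}
\item[(i)] $X$ is diffeomorphic to $\Sph^4$.
\item[(ii)] $X$ is homeomorphic to $\CP^2$, and $\sV \leq \frac34$, with equality only if $(X,g)$ is conformally equivalent to the Fubini--Study metric.
\item[(iii)] $(X,g)$ is conformally equivalent to the Einstein product metric on $\Sph^2\times\Sph^2$.
\item[(iv)] $\min(b^+,b^-) \geq 16$ and $\sV < 0.721$.
\end{enumerate}
\end{prop}

\begin{proof}
By (A) and Myers' theorem, $\pi_1(X)$ is finite. The universal cover has positive Yamabe invariant, which is at most $\cY(\Sph^4) = \sqrt{384}\,\pi$ by Aubin's inequality \cite{LP}. Applying \eqref{e:YV} to the cover gives $|\pi_1(X)|\,\sV \leq 1$. Hence $X$ is simply connected.

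Orient $X$ so that $\tau \geq 0$, and let $k = b^- = \min(b^+,b^-)$. Then $2\chi - 3\tau = 4+4k-\tau$, and \eqref{e:CGB} becomes
\begin{align} \label{e:minus}
\sV + \frac{1}{8\pi^2}\int_X|W^-|^2\dV = 1 + k - \frac{\tau}{4}.
\end{align}

Suppose first that $k = 0$. Then $\sV \leq 1 - \tau/4$, so $\tau \leq 1$. If $\tau = 0$, then $\chi = 2$ and $\int_X|W|^2\dV = 16\pi^2(1-\sV) < 8\pi^2$, so (B) gives (i). If $\tau = 1$, then $\sV \leq \frac34$, and $X$ is homeomorphic to $\CP^2$ by Freedman's theorem \cite{Freedman}. When $\sV = \frac34$, \eqref{e:CGB} gives $\int_X|W^+|^2\dV = 12\pi^2$. By (C), $g$ is then conformal to a K\"ahler--Einstein metric of positive scalar curvature. The only del Pezzo surface with $b_2 = 1$ is $\CP^2$, and its K\"ahler--Einstein metric is unique up to scale and automorphisms \cite{BM}. This gives (ii).

Now suppose that $k \geq 1$. We apply \eqref{e:betti2} with the orientation reversed and insert it in \eqref{e:minus}, to get
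\begin{align} \label{e:key}
\sV \leq \frac{1+k-\tau/4}{1+2\big(\kappa\sqrt{k}+1-\kappa\big)^2}.
\end{align}

If $k = 1$, this forces $\tau = 0$ and $\sV = \frac23$. Then $\int_X|W^+|^2\dV = \frac{32}{3}\pi^2$ by \eqref{e:CGB}, and (C) applies again. The del Pezzo surfaces with $b_2 = 2$ are $\CP^1\times\CP^1$ and the one-point blow-up of $\CP^2$. The second has no K\"ahler--Einstein metric, by Matsushima's theorem \cite[Chapter 11]{Besse}. Together with \cite{BM}, this gives (iii).

Let $k \geq 2$. Since $\sV \geq \frac23$, \eqref{e:key} implies that $x = \sqrt{k}$ satisfies
\begin{align*}
(\kappa x + 1 - \kappa)^2 - \tfrac14(1+3x^2) \leq 0.
\end{align*}
The left-hand side is a concave quadratic polynomial in $x$, with roots
\begin{align*}
1 \qquad \text{and} \qquad \frac{\frac14 - (1-\kappa)^2}{\frac34 - \kappa^2} = 3.958\ldots > \sqrt{15}.
\end{align*}
Therefore $k \geq 16$. Finally, $1 + 4\kappa(1-\kappa) > 2\kappa^2$, so the denominator in \eqref{e:key} exceeds $2\kappa^2(1+k)$. Thus $\sV < 1/(2\kappa^2) < 0.721$, which gives (iv).
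\end{proof}

\begin{rmk}
Theorem \ref{t:conformal} needs only $\kappa^2 \geq \frac23$. If \eqref{e:betti2} held with $\kappa^2 = \frac34$, the same argument would eliminate case (iv). Our proof is limited by the condition $m^2 \leq \frac23$ in \eqref{e:numbers}, which fails just below $\kappa = \frac56$. We do not know whether \eqref{e:betti2} holds with $\kappa = 1$.
\end{rmk}

\section{The volume of a positive Einstein metric}

Let $(X^4,g)$ be Einstein with $\Ric = 3g$. Then $\cY(X,[g]) > 0$, and $16\pi^2\sV = \frac{1}{24}\int_XR^2\dV = 6\Vol(g)$. Since $\Vol(\Sph^4) = \frac83\pi^2$, this says that $\sV = \Vol(g)/\Vol(\Sph^4)$. To pass from Proposition \ref{p:list} to isometric rigidity we need two facts about oriented Einstein four-manifolds of positive scalar curvature.
\begin{enumerate}
\item[(D)] If $W^- \not\equiv 0$, then $\int_X|W^-|^2\dV \geq \frac{1}{24}\int_XR^2\dV$ \cite{GL, Gursky00}.
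\item[(E)] If $W^- \equiv 0$, then $(X,g)$ is homothetic to the standard $\Sph^4$ or $\CP^2$. This is Hitchin's theorem \cite[Theorem 13.30]{Besse}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{t:einstein}]
It suffices to prove the second statement, so assume that $\sV \geq \frac23$ and apply Proposition \ref{p:list}.

In cases (i) and (ii), orient $X$ so that $b^- = 0$. If $W^- \not\equiv 0$, then (D) and \eqref{e:minus} give $3\sV \leq 1$, a contradiction. So $W^- \equiv 0$. As $g$ is not round, (E) shows that $(X,g)$ is $\CP^2$ with the Fubini--Study metric, for which $\sV = \frac34$.

In case (iii), $g$ is conformal to the Einstein product metric. By Obata's theorem \cite{Obata}, a conformal class other than that of the round sphere contains at most one Einstein metric up to scale. Hence $g$ is the product metric. Case (iv) is the remaining alternative in the theorem.
\end{proof}

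\begin{proof}[Proof of Corollary \ref{c:five}]
Let $v > \frac34$ be the asymptotic volume ratio. By \cite{CC}, a tangent cone at infinity is a metric cone $C(X)$ over a compact connected space of volume $v\Vol(\Sph^4)$. Every ball in $C(X)$ has at least $v$ times the Euclidean volume.

At a point other than the vertex, a tangent cone of $C(X)$ has the form $\mathbb{R}\times C(Z)$. This is again a noncollapsed limit of Ricci-flat manifolds, so its singular set has codimension at least four \cite{CN}, and it is smooth and Ricci-flat elsewhere \cite{Anderson, CC}. Thus $Z$ is a smooth Einstein three-manifold with $\Ric = 2g_Z$, and hence a quotient of the unit sphere $\Sph^3$. Its volume is at least $v\Vol(\Sph^3) > \frac12\Vol(\Sph^3)$, so $Z = \Sph^3$.

It follows that $C(X)$ is smooth away from the vertex, and that $X$ is a closed Einstein four-manifold with $\Ric = 3g$ and volume greater than $\frac34\Vol(\Sph^4)$. By Theorem \ref{t:einstein} it is the round sphere. Hence $v = 1$, and the equality case of the Bishop--Gromov theorem completes the proof.
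\end{proof}

\end{document}
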